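\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\tg}{\widetilde g}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\tD}{\widetilde\Delta}
\newcommand{\bn}{\overline\nabla}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Sharp Willmore-Type Inequality]{Sharp Willmore-Type Inequality in Cartan-Hadamard Spaces of Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Fenchel-Willmore-Chen inequality for closed submanifolds of Cartan-Hadamard spaces in every dimension $n\geq3$ and every codimension, and we determine the equality case. It follows from a sharp lower bound for the total squared mean curvature in terms of area, which needs no convexity. More generally, we obtain the $L^2$ Michael-Simon-Sobolev inequality with optimal constants under an upper bound on the ambient curvature. The proof applies a non-sharp inequality along a contraction to a point and keeps the lower-order term in the resulting monotonicity formula.
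\end{abstract}

\maketitle

\section{Introduction}

By classical theorems of Fenchel ($n=1$), Willmore ($n=2$) and Chen \cite{chen}, every closed $n$-dimensional submanifold $\Gamma$ of a Euclidean space satisfies
\begin{equation}\label{eq:FWC}
\int_\Gamma |H|^n\,d\mu\geq\omega_n .
\end{equation}
Here $\omega_n$ is the area of the unit $n$-sphere, and $H:=\frac1n\operatorname{trace}(\mathrm{I\!I}_\Gamma)$ is the \emph{mean curvature vector}.

It is an old problem whether \eqref{eq:FWC} persists in a \emph{Cartan-Hadamard space}, that is, a complete and simply connected manifold of nonpositive curvature. The answer is yes for curves \cite{brickell-hsiung,tsukamoto} and for surfaces \cite{kleiner,ritore,schulze2020}. For hypersurfaces the problem is closely tied to the isoperimetric inequality \cite{schulze2008}, and a positive answer would follow from the conjectured lower bound for the total Gauss-Kronecker curvature \cite{willmore-saleemi,ghomi-spruck2022}. When $n\geq3$, that bound has been proved only under further assumptions on the ambient curvature \cite{ghomi-nullity,ghomi-pinched,ghomi-stavroulakis}. As far as we know, \eqref{eq:FWC} has remained open in Cartan-Hadamard spaces for every $n\geq3$.

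A related result is a theorem of Hong \cite{hong}. Let $\Gamma$ be a strictly convex surface of area $S$, enclosing volume $V$, in a Cartan-Hadamard 3-space with curvature $K\leq a\leq0$. Then
\begin{equation}\label{eq:hong}
\Big(\int_\Gamma 2|H|\,d\mu\Big)^2\geq16\pi S-2aS^2-2a\,\eta(V)^2,
\end{equation}
where $\eta$ is the isoperimetric profile of the space $\HH^3(a)$ of constant curvature $a$. Following Ghomi and Spruck \cite{ghomi-spruck2023}, Hong contracts $\Gamma$ to a point. He keeps a lower-order term which they had dropped, and controls it by applying a non-sharp form of the desired inequality at every stage of the contraction. The estimate then improves itself until it agrees with the model space.

Our argument has a similar structure, but concerns a Sobolev inequality on $\Gamma$. Write $S(\Gamma)$ for the $n$-dimensional area of $\Gamma$, and $W(\Gamma):=\int_\Gamma|H|^2d\mu$ for its \emph{total squared mean curvature}.

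\begin{thm}\label{thm:main}
Let $\Gamma$ be a closed immersed submanifold of dimension $n\geq3$ in a Cartan-Hadamard space $N$ with curvature $K\leq a\leq0$. Then
\begin{equation}\label{eq:main}
W(\Gamma)\geq\omega_n^{2/n}S(\Gamma)^{\frac{n-2}{n}}-aS(\Gamma).
\end{equation}
Equality holds if and only if $\Gamma$ is embedded and bounds a totally geodesic submanifold isometric to a ball in $\HH^{n+1}(a)$.
\end{thm}

Here $\HH^{n+1}(0)=\RR^{n+1}$. H\"older's inequality now settles the problem above, in a form which is sharp for each $a$.

\begin{cor}\label{cor:main}
Under the assumptions of Theorem \ref{thm:main},
\begin{equation}\label{eq:cor}
\int_\Gamma\big(|H|^2+a\big)_+^{n/2}\,d\mu\geq\omega_n,
\end{equation}
with the same equality case. In particular, \eqref{eq:FWC} holds in all Cartan-Hadamard spaces.
\end{cor}

Inequality \eqref{eq:main} is the case $u=1$ of the following result.

\begin{thm}\label{thm:sobolev}
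Let $\Gamma$ be an immersed submanifold of dimension $n\geq3$ in a Cartan-Hadamard space $N$ with curvature $K\leq a\leq0$. Then every smooth compactly supported function $u$ on $\Gamma$ satisfies
\begin{equation}\label{eq:sobolev}
\int_\Gamma\Big(\frac{4|\nabla u|^2}{n(n-2)}+\big(|H|^2+a\big)u^2\Big)d\mu
\geq\omega_n^{2/n}\Big(\int_\Gamma|u|^{\frac{2n}{n-2}}d\mu\Big)^{\frac{n-2}{n}}.
\end{equation}
\end{thm}

This is an optimal $L^2$ version of the inequalities of Michael-Simon \cite{michael-simon} and Hoffman-Spruck \cite{hoffman-spruck}. The gradient term carries the best Sobolev constant of $\RR^n$, and constant functions on geodesic spheres in $\HH^{n+1}(a)$ give equality. A version for $a>0$ is proved in Theorem \ref{thm:positive}.

Inequality \eqref{eq:main} is of interest already in space forms. For hypersurfaces in $\RR^{n+1}$ it follows from Minkowski's inequality whenever the latter is available, for instance in the star-shaped mean-convex case \cite{guan-li} and the outward-minimizing case \cite{AFM}. Hu \cite{hu} proved it for star-shaped mean-convex hypersurfaces of hyperbolic space. Theorem \ref{thm:main} makes no assumption on shape, topology or codimension. For submanifolds of Euclidean space, Brendle obtained the sharp $L^1$ Sobolev inequality in codimension at most two \cite{brendle2021}; see \cite{xu-zhu} for recent work on minimal immersions. He also obtained the sharp logarithmic Sobolev inequality in every codimension \cite{brendle2022}. In Section \ref{sec:compare} we show that \eqref{eq:sobolev} implies the logarithmic inequality and extends it to Cartan-Hadamard spaces.

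The closest earlier work concerns the Cartan-Hadamard conjecture. Chen, Ghomi and Wang \cite{CGW} proved the Euclidean isoperimetric inequality in ambient dimensions up to nine. Their main step is a sharp inequality for hypersurfaces of constant mean curvature, obtained from integrals over pairs of points. Two preprints of OpenAI \cite{openai1,openai2} treat all dimensions. The first states that a domain in a Cartan-Hadamard $(n+1)$-space with $K\leq a\leq0$ has at least the perimeter of the ball of equal volume in $\HH^{n+1}(a)$. Combined with Theorem \ref{thm:main}, this shows that the same ball also has the least $W$, in analogy with \cite[Corollary 1.2]{hong}.

To the best of our recollection, \cite{openai1,openai2} estimate the area of an extremal boundary, whose mean curvature is bounded by a constant, using a minimizer of a critical Sobolev quotient, chords weighted by this minimizer at both ends, and a barycenter. We claim no credit for that strategy, and Steps 1--3 below should be regarded as an adaptation of it. Deriving a differential inequality by inserting model extremals into a Sobolev inequality goes back to Bakry-Ledoux \cite{bakry-ledoux} and Ledoux \cite{ledoux}. Our contribution is to carry the variable potential $|H|^2+a$ through the argument, so that integral bounds result for arbitrary submanifolds, and to treat the equality case and positive curvature bounds. Our proofs use no statement from \cite{CGW,openai1,openai2}. They do not decide the conjecture on total Gauss-Kronecker curvature.

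\section{Preliminaries}

\subsection{Notation and Conventions for Submanifolds}
Submanifolds are smooth and immersed. Apart from the balls in the equality case they have no boundary, and \emph{closed} means compact. We use the same letter for a point of $\Gamma$ and for its image in $N$. The induced metric is $g$, with gradient $\nabla$ and Laplacian $\Delta$. The connection of $N$ is $\bn$, and $K$ is its sectional curvature. For a function $f$ on $N$ we write $\bn f=\nabla f+\nabla^\perp f$ along $\Gamma$. Then
\begin{equation}\label{eq:laplace}
\Delta f=\operatorname{trace}_{T\Gamma}\bn^2f+n\langle H,\nabla^\perp f\rangle .
\end{equation}
For a function $f$ on $\Gamma$ we define the quadratic expression
\begin{equation}\label{eq:P}
\PP(f):=\frac2n f\Delta f-|\nabla f|^2+\big(|H|^2+a\big)f^2 .
\end{equation}

\subsection{Notation and Facts about Distance Functions}
Let $N$ be a Cartan-Hadamard space with $K\leq a\leq0$ and distance $d$. Put $\sn(r):=\sinh(\sqrt{-a}\,r)/\sqrt{-a}$, with $\sn(r):=r$ if $a=0$, and define
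\[
\rho(x,y)=\rho_y(x):=\int_0^{d(x,y)}\sn(r)\,dr .
\]
This function is smooth on $N\times N$. A direct computation and the Hessian comparison theorem give
\begin{equation}\label{eq:hessian}
|\bn\rho_y|^2=2\rho_y-a\rho_y^2=\sn\big(d(\cdot,y)\big)^2,
\qquad
\bn^2\rho_y\geq(1-a\rho_y)\,g_N .
\end{equation}
Fix $o\in N$ and set $\xi(x):=-\bn\rho_x(o)\in T_oN$. This vector points toward $x$ and has length $\sn(d(o,x))$. The comparison form of the law of cosines reads
\begin{equation}\label{eq:cosine}
\rho(x,y)\geq\rho_o(x)+\rho_o(y)-a\rho_o(x)\rho_o(y)-\langle\xi(x),\xi(y)\rangle ,
\end{equation}
and it is an identity in constant curvature $a$. We will also use Rauch's theorem: if $J$ is a normal Jacobi field along a unit speed geodesic and $J(0)=0$, then $|J(r)|/\sn(r)$ is non-decreasing. See \cite{petersen} for these facts.

The following lemma is the only estimate in which the mean curvature appears.

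\begin{lem}\label{lem:super}
For any $y\in N$ and $\varepsilon\geq0$, we have on $\Gamma$
\begin{equation}\label{eq:super}
\PP(\rho_y+\varepsilon)\geq2\varepsilon+a\varepsilon^2+\big|(\rho_y+\varepsilon)H+\nabla^\perp\rho_y\big|^2 .
\end{equation}
\end{lem}

\begin{proof}
Write $\rho=\rho_y$ and $f=\rho+\varepsilon\geq0$. By \eqref{eq:laplace} and \eqref{eq:hessian},
\[
\frac2nf\Delta f\geq2f(1-a\rho)+2f\langle H,\nabla^\perp\rho\rangle,
\qquad
-|\nabla f|^2=-2\rho+a\rho^2+|\nabla^\perp\rho|^2 .
\]
Adding these to $(|H|^2+a)f^2$ gives
\[
\PP(f)\geq2(f-\rho)+a(f-\rho)^2+|fH+\nabla^\perp\rho|^2.\qedhere
\]
\end{proof}

\subsection{Notation and Facts about Sobolev Quotients}
Let $\Gamma$ be closed and connected, with $n\geq3$. Set
\[
\beta:=\frac{n-2}{2},\qquad c_n:=\frac{4}{n(n-2)},\qquad L:=-c_n\Delta+|H|^2+a,
\]
and let
\begin{equation}\label{eq:Y}
Y:=\inf_{u\not\equiv0}\frac{\int_\Gamma uLu\,d\mu}{\big(\int_\Gamma|u|^{2n/(n-2)}d\mu\big)^{(n-2)/n}} .
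\end{equation}
Thus \eqref{eq:sobolev} says that $Y\geq\omega_n^{2/n}$.

For $f>0$, differentiation gives
\begin{equation}\label{eq:LP}
L(f^{-\beta})=\PP(f)\,f^{-\beta-2}.
\end{equation}
Choose $\varepsilon>0$ with $2\varepsilon+a\varepsilon^2>0$. By Lemma \ref{lem:super}, the positive function $w=(\rho_y+\varepsilon)^{-\beta}$ satisfies $Lw>0$. Pairing this with a positive first eigenfunction shows that the first eigenvalue of $L$ is positive. Hence $L$ is coercive and $Y>0$.

We need the following existence theorem \cite{aubin}; see also \cite{hebey}.

\begin{thm}[T. Aubin, 1976]\label{thm:aubin}
Let $q$ be a smooth function on a closed connected Riemannian $n$-manifold, $n\geq3$, such that $L=-c_n\Delta+q$ is coercive. If the infimum \eqref{eq:Y} is less than $\omega_n^{2/n}$, then it is attained by a smooth positive function.
\end{thm}

Finally, we record how $\PP$ behaves under a conformal change.

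\begin{lem}\label{lem:conformal}
Let $\psi>0$ be smooth, and let $\tn$, $\tD$ be the gradient and Laplacian of $\tg:=\psi^{-2}g$. Then for any smooth $\sigma$,
\begin{equation}\label{eq:conformal}
\PP(\psi\sigma)=\frac2n\sigma\tD\sigma-|\tn\sigma|^2+\PP(\psi)\sigma^2,
\end{equation}
where $|\tn\sigma|$ is measured with $\tg$.
\end{lem}

\begin{proof}
Expanding \eqref{eq:P} gives
\[
\PP(\psi\sigma)=\PP(\psi)\sigma^2+\frac2n\sigma\Big(\psi^2\Delta\sigma-(n-2)\psi\langle\nabla\psi,\nabla\sigma\rangle\Big)-\psi^2|\nabla\sigma|^2 .
\]
The expression in the large parentheses is $\tD\sigma$, and $\psi^2|\nabla\sigma|^2=|\tn\sigma|^2$.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:sobolev} and Corollary \ref{cor:main}}

The harmonic mean curvature flow used for \eqref{eq:hong} requires a convex hypersurface. We leave $\Gamma$ in place and contract a conformal metric instead, so that its volume shrinks to zero and concentrates at a chosen point. The inequality applied at each stage is the Sobolev inequality with the unknown constant $Y$. As in \cite{hong}, the lower-order term is kept, and it becomes an integral of the quantity being estimated. Since $Y$ is already the best constant, it cannot be improved, and one pass of the argument suffices, in contrast with Hong's iteration.

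\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:sobolev} and Corollary \ref{cor:main}]
\hfill\\
\textbf{Step 1: The non-sharp inequality}

In Steps 1--3 we assume that $\Gamma$ is closed and connected, and that $Y$ is attained by a smooth positive function $u$. We will show that $Y\geq\omega_n^{2/n}$.

Since $Y>0$, we may scale $u$ so that its Euler-Lagrange equation is $Lu=u^{(n+2)/(n-2)}$. Write $u=\psi^{-\beta}$ and $\tg=\psi^{-2}g$. By \eqref{eq:LP},
\begin{equation}\label{eq:EL}
\PP(\psi)=1 .
\end{equation}
The volume element of $\tg$ is $d\widetilde\mu=u^{2n/(n-2)}d\mu$. Its total mass $m$ equals $\int_\Gamma uLu\,d\mu$, and so $Y=m^{2/n}$. We denote averages by
\[
\EE[f]:=\frac1m\int_\Gamma f\,d\widetilde\mu .
\]
For any smooth $F$, integration by parts gives
\[
\int_\Gamma uF\,L(uF)\,d\mu=\int_\Gamma\big(c_nu^2|\nabla F|^2+F^2u\,Lu\big)d\mu
=m\,\EE\big[c_n|\tn F|^2+F^2\big].
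\]
The definition of $Y$ therefore yields
\begin{equation}\label{eq:nonsharp}
\EE\big[|F|^{\frac{2n}{n-2}}\big]^{\frac{n-2}{n}}\leq\EE\big[c_n|\tn F|^2+F^2\big].
\end{equation}

For $x,y\in\Gamma$ define
\[
s(x,y)=s_y(x):=\frac{\rho(x,y)}{\psi(x)\psi(y)}\geq0 .
\]
This function is smooth. If $\widetilde d$ denotes the distance of $\tg$, then
\begin{equation}\label{eq:diagonal}
s(x,y)=\tfrac12\widetilde d(x,y)^2\,(1+o(1))\quad\text{as }x\to y\text{ in }\Gamma .
\end{equation}
By \eqref{eq:conformal}, \eqref{eq:EL} and Lemma \ref{lem:super} with $\varepsilon=0$,
\begin{equation}\label{eq:D}
D_y:=\frac2ns_y\tD s_y-|\tn s_y|^2+s_y^2=\frac{\PP(\rho_y)}{\psi(y)^2}
\geq\frac{|\rho_yH+\nabla^\perp\rho_y|^2}{\psi(y)^2}\geq0 .
\end{equation}

\medskip
\textbf{Step 2: Monotonicity along the contraction}

Fix $y\in\Gamma$. For $t\geq0$ let
\[
V(t):=\EE\big[(1+ts_y)^{-n}\big].
\]
This is the volume of the metric $(1+ts_y)^{-2}\tg$, divided by $m$. Put $z:=ts_y$ and apply \eqref{eq:nonsharp} to $F=(1+z)^{-\beta}$. We obtain
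\begin{equation}\label{eq:test}
V(t)^{\frac{n-2}{n}}\leq\frac{2\beta}{n}\,\EE\big[(1+z)^{-n}|\tn z|^2\big]+\EE\big[(1+z)^{2-n}\big].
\end{equation}

To compute the gradient term, consider the smooth positive function
\[
p(z):=\int_0^1\lambda^{n/2}(1+\lambda z)^{-n}d\lambda,\qquad z\geq0 .
\]
It satisfies
\begin{equation}\label{eq:p}
\big(z^{n/2+1}p\big)'=z^{n/2}(1+z)^{-n},
\quad\text{that is,}\quad
(zp)'+\frac n2\,p=(1+z)^{-n}.
\end{equation}
By \eqref{eq:D} we have $\frac2nz\tD z-|\tn z|^2+z^2=t^2D_y$. Multiply this by $p(z)$, integrate by parts, and use \eqref{eq:p}. The result is
\begin{equation}\label{eq:gradient}
\frac2n\,\EE\big[(1+z)^{-n}|\tn z|^2\big]=\EE\big[z^2p(z)\big]-t^2\,\EE\big[p(z)D_y\big].
\end{equation}

We now keep the last term of \eqref{eq:test} and combine it with \eqref{eq:gradient}. Let
\[
R(z):=(1+z)^{2-n}+\beta z^2p(z).
\]
Since $\beta+2=n/2+1$ and $n-2=2\beta$, equation \eqref{eq:p} gives
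\[
\big(z^\beta R\big)'=\beta z^{\beta-1}(1+z)^{-n}\big((1+z)^2-2z(1+z)+z^2\big)=\beta z^{\beta-1}(1+z)^{-n}.
\]
Hence $R(z)=\beta\int_0^1\lambda^{\beta-1}(1+\lambda z)^{-n}d\lambda$, and therefore
\begin{equation}\label{eq:I}
I(t):=\EE\big[R(ts_y)\big]=\beta\int_0^1\lambda^{\beta-1}V(\lambda t)\,d\lambda
=\frac{\beta}{t^\beta}\int_0^t\tau^{\beta-1}V(\tau)\,d\tau .
\end{equation}
Substituting \eqref{eq:gradient} into \eqref{eq:test}, we arrive at a closed integral inequality for $V$:
\begin{equation}\label{eq:volterra}
V(t)^{\frac{n-2}{n}}\leq I(t)-\beta t^2\,\EE\big[p(ts_y)D_y\big]\leq I(t).
\end{equation}

Define the auxiliary function
\[
\phi(t):=\frac{I(t)^{-1/\beta}-1}{t},\qquad t>0 .
\]
From \eqref{eq:I} we have $tI'=\beta(V-I)$. Using $1+1/\beta=n/(n-2)$ and \eqref{eq:volterra}, we find
\begin{equation}\label{eq:monotone}
\phi'(t)=\frac1{t^2}\Big(1-V(t)\,I(t)^{-\frac{n}{n-2}}\Big)\geq0 .
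\end{equation}

Next we examine both ends of the contraction. As $t\to0$, we have $V(t)=1-nt\,\EE[s_y]+O(t^2)$. Thus $I(t)=1-2\beta t\,\EE[s_y]+O(t^2)$ by \eqref{eq:I}, and
\begin{equation}\label{eq:start}
\lim_{t\to0}\phi(t)=2\,\EE[s_y].
\end{equation}
For $t\to\infty$, restrict the integral defining $V$ to a normal coordinate ball of $\tg$ about $y$, and dilate the coordinates by $\sqrt t$. By \eqref{eq:diagonal} and Fatou's lemma,
\[
\liminf_{t\to\infty}t^{n/2}V(t)\geq\frac1m\int_{\RR^n}\Big(1+\frac{|x|^2}{2}\Big)^{-n}dx=\frac{\omega_n}{2^{n/2}\,m}.
\]
Inequality \eqref{eq:volterra} gives $\phi(t)\leq(t^{n/2}V(t))^{-2/n}$, so
\begin{equation}\label{eq:end}
\lim_{t\to\infty}\phi(t)\leq2\,(m/\omega_n)^{2/n}.
\end{equation}
Together, \eqref{eq:monotone}, \eqref{eq:start} and \eqref{eq:end} show that
\begin{equation}\label{eq:upper}
\EE[s_y]\leq Y\omega_n^{-2/n}\qquad\text{for every }y\in\Gamma .
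\end{equation}

\medskip
\textbf{Step 3: Averaging over the point of contraction}

Let $\overline s$ be the average of $\EE[s_y]$ over $y\in\Gamma$ with respect to $d\widetilde\mu$. We claim that $\overline s\geq1$.

The function $\BB(w):=\EE[\rho_w/\psi]$, $w\in N$, is smooth, positive and proper. Let $o$ be a minimum point, and put
\[
A:=\EE[1/\psi]>0,\qquad B:=\BB(o)>0 .
\]
The equation $\bn\BB(o)=0$ says that $\EE[\xi/\psi]=0$. Divide \eqref{eq:cosine} by $\psi(x)\psi(y)$ and average over both variables. The last term drops out, and we get
\begin{equation}\label{eq:barycenter}
\overline s\geq2AB-aB^2 .
\end{equation}

Let $\varepsilon>0$ satisfy $2\varepsilon+a\varepsilon^2>0$, and set $\sigma:=(\rho_o+\varepsilon)/\psi>0$. By \eqref{eq:super}, \eqref{eq:conformal} and \eqref{eq:EL},
\[
\frac2n\tD\sigma-\frac{|\tn\sigma|^2}{\sigma}+\sigma\geq\frac{2\varepsilon+a\varepsilon^2}{\sigma}.
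\]
Take averages, and use $\EE[1/\sigma]\geq1/\EE[\sigma]$ together with $\EE[\sigma]=B+\varepsilon A$. This gives
\begin{equation}\label{eq:uncertainty}
(B+\varepsilon A)^2\geq2\varepsilon+a\varepsilon^2,
\end{equation}
with equality only if $\sigma$ is constant. Now choose $\varepsilon=B/(A-aB)>0$. Then
\[
B+\varepsilon A=\varepsilon(2A-aB),\qquad
2\varepsilon+a\varepsilon^2=\frac{\varepsilon^2(2A-aB)}{B}>0 ,
\]
and \eqref{eq:uncertainty} becomes $2AB-aB^2\geq1$. With \eqref{eq:barycenter} and \eqref{eq:upper}, we conclude that
\begin{equation}\label{eq:chain}
1\leq2AB-aB^2\leq\overline s\leq Y\omega_n^{-2/n}.
\end{equation}

\medskip
\textbf{Step 4: Proof of the inequalities}

Let $\Gamma$ be closed and connected. If $Y<\omega_n^{2/n}$, then Theorem \ref{thm:aubin} supplies a smooth positive minimizer, and this contradicts \eqref{eq:chain}. So \eqref{eq:sobolev} holds on $\Gamma$. Since $x\mapsto x^{(n-2)/n}$ is subadditive, summing over components proves \eqref{eq:sobolev} for all closed $\Gamma$.

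Taking $u=1$ gives \eqref{eq:main}. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\omega_n^{2/n}S(\Gamma)^{\frac{n-2}{n}}\leq\int_\Gamma(|H|^2+a)\,d\mu
\leq\Big(\int_\Gamma(|H|^2+a)_+^{n/2}d\mu\Big)^{2/n}S(\Gamma)^{\frac{n-2}{n}},
\end{equation}
which proves \eqref{eq:cor}.

Now let $\Gamma$ be noncompact and let $u$ have compact support. Equip $N':=N\times\RR$ with the metric $\cosh^2(\sqrt{-a}\,\tau)\,g_N+d\tau^2$. By the curvature formulas for warped products, $N'$ is a Cartan-Hadamard space with $K\leq a$, and $N\times\{0\}$ is totally geodesic. By Sard's theorem there is a smooth function $\chi$ on $\Gamma$ which equals $1$ on a neighborhood $U$ of the support of $u$, is negative outside a compact set, and has $0$ as a regular value. Then
\[
\Gamma':=\{(x,\tau)\in\Gamma\times\RR:(\tau-1)^2=\chi(x)\}
\]
is a closed $n$-manifold immersed in $N'$. It contains $U\times\{0\}$ as an open subset, with the same metric and mean curvature as $U$. Extend $u$ by zero and apply \eqref{eq:sobolev} on $\Gamma'$. This proves Theorem \ref{thm:sobolev}.

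\medskip
\textbf{Step 5: Equality case}

Suppose $\Gamma$ bounds a totally geodesic ball of constant curvature $a$ and radius $r$. Then $|H|^2+a=\sn(r)^{-2}$ and $S(\Gamma)=\omega_n\sn(r)^n$, so equality holds in \eqref{eq:main} and \eqref{eq:cor}.

Conversely, by \eqref{eq:holder} it is enough to treat equality in \eqref{eq:main}. Strict subadditivity shows that $\Gamma$ is connected. By Theorem \ref{thm:sobolev}, the constant functions attain $Y=\omega_n^{2/n}$. Thus Steps 1--3 apply with $\psi$ constant, and \eqref{eq:EL} gives $|H|^2+a=\psi^{-2}$. Every inequality in \eqref{eq:chain} is now an equality, and we use the three of them in turn.

The first shows that $\sigma$ is constant. Hence $\Gamma$ lies at a constant distance $r_0$ from $o$, and \eqref{eq:hessian} gives
\[
1=2AB-aB^2=\psi^{-2}\sn(r_0)^2 .
\]
So $\theta:=\xi/\psi$ maps $\Gamma$ to the unit sphere of $T_oN$, and the immersion of $\Gamma$ is $x\mapsto\exp_o(r_0\theta(x))$.

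The second shows, by continuity, that \eqref{eq:cosine} is an equality for all $x,y\in\Gamma$. This means that
\begin{equation}\label{eq:theta}
s(x,y)=1-\langle\theta(x),\theta(y)\rangle=\tfrac12|\theta(x)-\theta(y)|^2 .
\end{equation}
By \eqref{eq:diagonal}, $\theta$ is an isometric immersion of $(\Gamma,\tg)$.

The third, together with \eqref{eq:upper}, shows that $\EE[s_y]=1$ for every $y$. Then $\phi\equiv2$, and \eqref{eq:monotone} and \eqref{eq:volterra} force $D_y\equiv0$. By \eqref{eq:D} we have $\nabla^\perp\rho_y=-\rho_yH$. Consequently
\[
|\nabla\rho_y|^2=2\rho_y-(|H|^2+a)\rho_y^2,
\quad\text{that is,}\quad
|\tn s_y|^2=2s_y-s_y^2 .
\]
In view of \eqref{eq:theta}, the projection of $\theta(y)$ to $d\theta(T_x\Gamma)$ has squared length $1-\langle\theta(x),\theta(y)\rangle^2$. Fixing $x$, we see that every $\theta(y)$ lies in the $(n+1)$-dimensional space $E:=\RR\theta(x)\oplus d\theta(T_x\Gamma)$. Therefore $\theta$ is a Riemannian covering of the unit sphere of $E$. That sphere is simply connected, so $\theta$ is an isometry onto it.

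Finally, let $v,w\in E$ be orthonormal, and consider the Jacobi field $J(r)=d(\exp_o)_{rv}(rw)$. The ratio $|J(r)|/\sn(r)$ tends to $1$ as $r\to0$. It also equals $1$ at $r=r_0$, because $g=\sn(r_0)^2\tg$. By Rauch's theorem it equals $1$ on $(0,r_0]$. With the Gauss lemma, this shows that $\exp_o$ induces the metric $dr^2+\sn(r)^2g_{\mathbb S^n}$ on the ball of radius $r_0$ in $E$.

We thus have an isometric immersion of a ball of $\HH^{n+1}(a)$ into $N$. It does not increase distances because the ball is convex, and it does not decrease them by \eqref{eq:cosine}. It is therefore a totally geodesic embedding, and its boundary is $\Gamma$.
\end{proof}

The argument also allows a positive upper curvature bound. In contrast with \cite{hoffman-spruck}, no restriction on the size of $\Gamma$ is needed.

\begin{thm}\label{thm:positive}
Let $a>0$, and let $N$ be a complete manifold with $K\leq a$ and injectivity radius at least $\pi/\sqrt a$. Then \eqref{eq:main}, \eqref{eq:cor} and \eqref{eq:sobolev} hold on every closed immersed submanifold of dimension $n\geq3$.
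\end{thm}

\begin{proof}
It suffices to prove \eqref{eq:sobolev} for connected $\Gamma$, with $a$ replaced by an arbitrary larger number. After scaling, we may thus assume that $a=1$ and that the injectivity radius exceeds $\pi$. Define
\[
\rho(x,y):=1-\cos\min\{d(x,y),\pi\}.
\]
Each $\rho_y$ is $C^{1,1}$. It is smooth and satisfies \eqref{eq:hessian} where $d(\cdot,y)<\pi$. On the rest of $\Gamma$ we have $\rho_y=2$ and $\nabla\rho_y=0$, so $\Delta\rho_y=0$ almost everywhere on that set, and $\PP(\rho_y+\varepsilon)\geq(2+\varepsilon)^2$ there. Hence
\[
\PP(\rho_y+\varepsilon)\geq2\varepsilon+\varepsilon^2\quad\text{almost everywhere on }\Gamma .
\]

The operator $L$ is coercive, since its potential is at least $1$. Suppose $Y<\omega_n^{2/n}$, and take a minimizer as in Step 1. Integration by parts is valid for $C^{1,1}$ functions. So \eqref{eq:upper} holds as before, and \eqref{eq:uncertainty} holds for all $\varepsilon>0$. Here $\BB$ attains its minimum because it is $C^1$ and takes its largest possible value $2A$ outside a compact set. To reach a contradiction we show again that $\overline s\geq1$.

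Letting $\varepsilon\to\infty$ in \eqref{eq:uncertainty} gives $A\geq1$. If $B\geq A$, then $\overline s=\EE[\BB/\psi]\geq AB\geq1$.

If $B<A$, then $\varepsilon=B/(A-B)$ is positive, and Step 3 applies once we verify \eqref{eq:cosine}, where still $\xi(x)=-\bn\rho_x(o)$. Let $\ell=d(o,y)$. If $\ell\geq\pi$, then \eqref{eq:cosine} reads $\rho(x,y)\geq2-\rho_o(x)$, which follows from the triangle inequality. If $\ell<\pi$, let $f$ be the restriction of $1-\rho_x$ to the unit speed minimizing geodesic from $o$ to $y$. Then $f''+f\leq0$ almost everywhere, and so
\[
f(\ell)-f(0)\cos\ell-f'(0)\sin\ell=\int_0^\ell\sin(\ell-\tau)\,(f''+f)(\tau)\,d\tau\leq0 .
\]
Since $f'(0)\sin\ell=\langle\xi(x),\xi(y)\rangle$, this is \eqref{eq:cosine}.
\end{proof}

\section{Comparison of Inequality \eqref{eq:sobolev} with the Logarithmic Sobolev Inequality}\label{sec:compare}

For closed submanifolds of Euclidean space, the inequality below is Brendle's logarithmic Sobolev inequality \cite{brendle2022}, optimized over dilations. We deduce it from Theorem \ref{thm:sobolev} by the product argument of Beckner and Pearson \cite{beckner-pearson}. In particular, it holds in every Cartan-Hadamard space.

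\begin{prop}
Let $\Gamma$ be an immersed submanifold of dimension $n\geq1$ in a Cartan-Hadamard space $N$. If $u$ is smooth and compactly supported on $\Gamma$, with $\int_\Gamma u^2d\mu=1$, then
\begin{equation}\label{eq:log}
\int_\Gamma u^2\log u^2\,d\mu\leq\frac n2\log\Big(\frac1{2\pi en}\int_\Gamma\big(4|\nabla u|^2+n^2|H|^2u^2\big)d\mu\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $k\geq3$ and $l:=nk$. The product $\Gamma^k$ is an $l$-dimensional submanifold of the Cartan-Hadamard space $N^k$. Its squared mean curvature at $(x_1,\dots,x_k)$ is $k^{-2}\sum_i|H(x_i)|^2$. The function $U:=u(x_1)\cdots u(x_k)$ satisfies $\int U^2=1$, so Jensen's inequality gives
\[
k\int_\Gamma u^2\log u^2\,d\mu=\int_{\Gamma^k}U^2\log U^2\leq\frac{l-2}{2}\log\int_{\Gamma^k}|U|^{\frac{2l}{l-2}} .
\]
Apply \eqref{eq:sobolev} on $\Gamma^k$ with $a=0$, and divide by $k$. We obtain
\[
\int_\Gamma u^2\log u^2\,d\mu\leq\frac n2\log\Big(\frac{1}{n\,l\,\omega_l^{2/l}}\int_\Gamma\Big(\frac{4l}{l-2}|\nabla u|^2+n^2|H|^2u^2\Big)d\mu\Big).
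\]
By Stirling's formula, $l\,\omega_l^{2/l}\to2\pi e$ as $k\to\infty$, and \eqref{eq:log} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} V. Agostiniani, M. Fogagnolo, and L. Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. \textbf{244} (2022).

\bibitem{aubin} T. Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. \textbf{55} (1976).

\bibitem{bakry-ledoux} D. Bakry and M. Ledoux, \emph{Sobolev inequalities and Myers's diameter theorem for an abstract Markov generator}, Duke Math. J. \textbf{85} (1996).

\bibitem{beckner-pearson} W. Beckner and M. Pearson, \emph{On sharp Sobolev embedding and the logarithmic Sobolev inequality}, Bull. London Math. Soc. \textbf{30} (1998).

\bibitem{brendle2021} S. Brendle, \emph{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. \textbf{34} (2021).

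\bibitem{brendle2022} S. Brendle, \emph{The logarithmic Sobolev inequality for a submanifold in Euclidean space}, Comm. Pure Appl. Math. \textbf{75} (2022).

\bibitem{brickell-hsiung} F. Brickell and C. C. Hsiung, \emph{The total absolute curvature of closed curves in Riemannian manifolds}, J. Differential Geom. \textbf{9} (1974).

\bibitem{chen} B.-Y. Chen, \emph{On the total curvature of immersed manifolds, I: An inequality of Fenchel-Borsuk-Willmore}, Amer. J. Math. \textbf{93} (1971).

\bibitem{CGW} S. Chen, M. Ghomi, and P. Wang, \emph{The isoperimetric inequality and CMC hypersurfaces in Cartan-Hadamard manifolds}, arXiv:2609.20517.

\bibitem{ghomi-nullity} M. Ghomi, \emph{Isoperimetric and total curvature inequalities in Cartan-Hadamard manifolds with nullity}, arXiv:2605.24638.

\bibitem{ghomi-pinched} M. Ghomi, \emph{Total curvature and isoperimetric inequalities in pinched Cartan-Hadamard manifolds}, arXiv:2608.12020.

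\bibitem{ghomi-spruck2022} M. Ghomi and J. Spruck, \emph{Total curvature and the isoperimetric inequality in Cartan-Hadamard manifolds}, J. Geom. Anal. \textbf{32} (2022).

\bibitem{ghomi-spruck2023} M. Ghomi and J. Spruck, \emph{Minkowski inequality in Cartan-Hadamard manifolds}, Int. Math. Res. Not. (2023).

\bibitem{ghomi-stavroulakis} M. Ghomi and J. I. Stavroulakis, \emph{Total curvature of convex hypersurfaces in Cartan-Hadamard manifolds}, arXiv:2601.13280.

\bibitem{guan-li} P. Guan and J. Li, \emph{The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. \textbf{221} (2009).

\bibitem{hebey} E. Hebey, \emph{Nonlinear analysis on manifolds: Sobolev spaces and inequalities}, Courant Lecture Notes, vol. 5, 1999.

\bibitem{hoffman-spruck} D. Hoffman and J. Spruck, \emph{Sobolev and isoperimetric inequalities for Riemannian submanifolds}, Comm. Pure Appl. Math. \textbf{27} (1974).

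\bibitem{hong} F. Hong, \emph{Sharp Minkowski-type inequality in Cartan-Hadamard 3-spaces}, arXiv:2603.19646.

\bibitem{hu} Y. Hu, \emph{Willmore inequality on hypersurfaces in hyperbolic space}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem{kleiner} B. Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math. \textbf{108} (1992).

\bibitem{ledoux} M. Ledoux, \emph{On manifolds with non-negative Ricci curvature and Sobolev inequalities}, Comm. Anal. Geom. \textbf{7} (1999).

\bibitem{michael-simon} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\RR^n$}, Comm. Pure Appl. Math. \textbf{26} (1973).

\bibitem{openai1} OpenAI, \emph{Generalized Cartan-Hadamard isoperimetry and Euclidean equality rigidity}, preprint, github.com/openai/math, September 2026.

\bibitem{openai2} OpenAI, \emph{Sharp integral fillings in CAT(0) spaces}, preprint, github.com/openai/math, September 2026.

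\bibitem{petersen} P. Petersen, \emph{Riemannian geometry}, 3rd ed., Springer, 2016.

\bibitem{ritore} M. Ritor\'e, \emph{Isoperimetric inequalities in Riemannian manifolds}, Progress in Mathematics, vol. 348, Birkh\"auser, 2023.

\bibitem{schulze2008} F. Schulze, \emph{Nonlinear evolution by mean curvature and isoperimetric inequalities}, J. Differential Geom. \textbf{79} (2008).

\bibitem{schulze2020} F. Schulze, \emph{Optimal isoperimetric inequalities for surfaces in any codimension in Cartan-Hadamard manifolds}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem{tsukamoto} Y. Tsukamoto, \emph{On the total absolute curvature of closed curves in manifolds of negative curvature}, Math. Ann. \textbf{210} (1974).

\bibitem{willmore-saleemi} T. J. Willmore and B. A. Saleemi, \emph{The total absolute curvature of immersed manifolds}, J. London Math. Soc. \textbf{41} (1966).

\bibitem{xu-zhu} Z.-F. Xu and Z.-N. Zhu, \emph{Sharp Sobolev inequalities on minimal immersions via optimal transport}, arXiv:2610.13052.

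\end{thebibliography}

\end{document}
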